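\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\area}{area}

\title{Non-ergodicity and Universality in Finite Area and Negative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $\bar X$ be a smooth, complete, connected Riemannian surface without boundary, of finite area and of curvature $K\le -1$. Its geodesic flow $(\phi_t)$ acts on the unit tangent bundle $U\bar X$ and preserves the Liouville measure, which is finite. We study two questions about this measure-preserving flow.

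\medskip
1) The question of \emph{ergodicity}: do negative curvature and finite area force every invariant set to have zero or full measure?

\medskip
2) The question of \emph{realization}: which abstract measure-preserving flows are isomorphic to the geodesic flow of such a surface?

\medskip
The classical answer to the first question needs two more assumptions.

\begin{theo}[Hopf \cite{Ho}; see also Anosov \cite{An}]\label{hopf}
If $K$ and its gradient are bounded on $\bar X$, in particular if $\bar X$ is closed, then the geodesic flow is ergodic for the Liouville measure.
\end{theo}

When $\bar X$ is closed, the second question also has a short answer. The flow is Bernoulli \cite{OW,Ra}. Its entropy equals the positive Lyapunov exponent and is at least the mean of $\sqrt{-K}$, see \cite{Ma}. In finite volume, Riquelme \cite{Ri} proved the entropy formula for pinched curvature with bounded derivatives; see also \cite[Chapter 7]{PPS} for the Liouville measure of non-compact manifolds. Burns, Masur and Wilkinson \cite{BMW} gave a criterion for ergodicity which allows unbounded curvature, provided that the geometry degenerates at a polynomial rate.

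A good deal of hyperbolicity remains without any such control. Orthogonal Jacobi fields which vanish at a point grow at least like $\sinh t$, every vector has a stable and an unstable horocycle, and the flow is topologically mixing by a theorem of Eberlein \cite{Eb}. The extra assumptions of Theorem \ref{hopf} serve to make the horocycle foliations regular. Ballmann, Brin and Burns \cite{BBB} showed that these foliations need not be H\"older continuous when the gradient of $K$ is unbounded. As far as we know, it was undecided whether finite area and $K\le-1$ alone imply ergodicity. They do not.

\begin{theo}\label{nonergodic}
There is a smooth, complete, connected surface of finite area and curvature $K\le -1$ whose geodesic flow is not ergodic for the Liouville measure. This flow can be chosen measurably isomorphic to the geodesic flow of a flat torus. It then has zero entropy, and no ergodic component of positive measure.
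\end{theo}

We deduce this from a complete answer to the second question. A \emph{reversible flow} is a measurable, measure-preserving flow $(\phi_t)$ on a standard probability space $Y$, together with a measure-preserving involution $\iota$ such that $\iota\phi_t=\phi_{-t}\iota$. We call it \emph{free} if, for almost every $y$,
\[
\phi_ty\neq y\quad\text{for all }t\ne0,\qquad\qquad \phi_ty\ne\iota y\quad\text{for all }t\in\R .
\]
An \emph{isomorphism} of reversible flows is an isomorphism of measure spaces which commutes almost everywhere with $\iota$ and with each $\phi_t$.

The geodesic flow of $\bar X$, with the normalized Liouville measure and $\iota v=-v$, is a free reversible flow. Indeed, there are only countably many closed geodesics, and $\phi_tv=-v$ would give $\phi_{t/2}v=-\phi_{t/2}v$. Our main result says that there is no other restriction.

\begin{theo}\label{main}
Every free reversible flow is isomorphic to the geodesic flow of a smooth, complete, connected, orientable surface $\bar X$ of finite area and curvature $K\le-1$, endowed with its normalized Liouville measure.

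Moreover, let $S$ be a connected, orientable, non-compact hyperbolic surface of finite area, let $C\subset S$ be compact, and let $\eps>0$. Then $\bar X$ can be chosen so that it has the same area as $S$, contains an isometric copy of a neighbourhood of $C$, and has curvature $-1$ outside a set of area at most $\eps$.
\end{theo}

Here and below, an isometric copy is the image of an embedding which preserves the Riemannian metric. The other statistical properties of the closed case can therefore fail as well, even when the flow is ergodic.

\begin{coro}\label{list}
Each of the following occurs for the Liouville measure of some complete surface of finite area with $K\le-1$.
\begin{itemize}
\item[\bf (i)] The geodesic flow is isomorphic to an irrational linear flow on the $2$-torus, and a set of full measure meets each stable horocycle in at most one vector.
\item[\bf (ii)] It is Bernoulli, with any prescribed entropy in $(0,\infty)$.
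\item[\bf (iii)] It is weakly mixing and not mixing.
\item[\bf (iv)] It is mixing and has zero entropy.
\item[\bf (v)] On an invariant set of measure $1/2$, it is isomorphic to any prescribed aperiodic probability-preserving flow.
\end{itemize}
\end{coro}

The idea of modifying a cusp comes from Dal'bo, Peign\'e, Picaud and Sambusetti \cite{DPPS}, who build on \cite{DOP}. They keep a large compact part of a hyperbolic manifold and cut geodesics into passages through this part and excursions into a cusp. They then redesign the cusp, as high up as needed, so that the excursions govern the whole system. This gives manifolds of finite volume whose flow is not ergodic for the \emph{Bowen--Margulis} measure. For that measure it is enough to prescribe the lengths of the excursions, which is done by a warped metric $dt^2+\tau(t)^2dx^2$ with a convex profile $\tau$.

For the Liouville measure we must prescribe where, and in which direction, an excursion comes back. Theorem \ref{router} shows that any reversible, measure-preserving rule can be approximated by attaching small handles of negligible area. Convex profiles then restore smoothness and completeness while keeping $K\le-1$. In Sections \ref{sectowers} and \ref{secexist} we repeat this operation infinitely often, each time joining the geodesic segments already built in the order dictated by the given flow.

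Two other sources should be credited. Theorem \ref{router} is a negatively curved analogue of the approximation of reflection laws by rough mirrors, due to Plakhov \cite{Pl} and to Angel, Burdzy and Sheffield \cite{ABS}; the difficulty here is that nothing is allowed to focus. The induction is a cutting and stacking argument, in the tradition of Anosov and Katok \cite{AK} and of Arnoux, Ornstein and Weiss \cite{AOW}. The latter realized every ergodic flow as a smooth flow on an open surface, but these models are not geodesic flows. Quas and Soo \cite{QS} realized ergodic flows of small enough entropy inside the geodesic flow of a closed negatively curved surface, but there the invariant measure is chosen to fit the flow. In Theorem \ref{main} it is always the Liouville measure.

\medskip
\noindent{\bf Remark.} Our surfaces have infinite genus, and their curvature is unbounded below. We make no claim about pinched curvature, finite topological type, or dimension $N\ge3$.

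\section{Geometry of negatively curved surfaces with boundary}

\subsection{Landscape}\label{landscape}

All measure spaces are standard and finite, $|E|$ denotes the measure of $E$, and null sets are ignored. We will use two elementary facts on convergence in measure.

\medskip
\noindent{\bf (F1)} Let $Z,Z'$ be Polish spaces with measures of the same total mass. Let $T_k\colon Z\to Z'$ be measure-preserving injections, defined outside sets whose measure tends to $0$, and suppose that $T_k\to T$ in measure. Then $T$ preserves the measure. If $f_k\to f$ in measure on $Z'$, with values in a Polish space, then $f_k\circ T_k\to f\circ T$ in measure.

\smallskip
The first assertion is checked on bounded continuous functions, and the second follows from Lusin's theorem applied to $f$. In particular, $f$ may be an indicator function, composition is continuous, and the convergence of the $T_k$ depends only on the measure spaces.

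\medskip
\noindent{\bf (F2)} Let $T_k,T$ preserve a measure on a compact metric space. If the images of this measure under $z\mapsto(z,T_kz)$ converge weakly to its image under $z\mapsto(z,Tz)$, then $T_k\to T$ in measure.

\smallskip
Indeed, for continuous $f$, the functions $f\circ T_k$ converge weakly in $L^2$ to $f\circ T$. They have the same norm as their limit, so they converge strongly.

\medskip
A \emph{piece} is a compact subsurface $P$, with piecewise geodesic boundary, of an oriented surface without boundary on which $K\le-1$. We require that $K=-1$ near $\partial P$ and that each component of $P$ has non-empty boundary. A piece need not be connected.

Let $B$ be a union of components of $\partial P$. A \emph{port} of $B$ is a unit vector based at a point $x\in B$ which is not a corner, and pointing into $P$. We write it $(x,\theta)$, where $\theta$ is the oriented angle from the inward normal. The space of ports is
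\[
\Sigma(B)=B\times(-\pi/2,\pi/2),\qquad\text{with the measure }\cos\theta\,dx\,d\theta .
\]
A geodesic \emph{enters by} the port $w$ if it crosses the boundary with velocity $w$, and \emph{leaves by} $w$ if it crosses with velocity $-w$.

\subsection{Two profiles}

The metric $dt^2+\tau(t)^2dx^2$ has curvature $-\tau''/\tau$. We need two choices of the profile $\tau$.

A \emph{cone surface} will mean a compact oriented surface which is smooth with $K\le-1$, except at finitely many interior points. Near each of these it is a hyperbolic cone of angle greater than $2\pi$.

\begin{lem}\label{smooth}
For small $r>0$, the disc of radius $r$ about a cone point can be replaced by a smooth disc with $K\le-1$, with the same metric near its boundary, and whose area tends to $0$ with $r$.
\end{lem}

\begin{proof}
The cone has profile $\omega\sinh t$, with $x\in\R/2\pi\Z$ and $\omega>1$. Define $t_0<0$ by $\sinh(r/2-t_0)=\omega\sinh(r/2)$. Let $\tau_0(t)=\sinh(t-t_0)$ for $t\le r/2$ and $\tau_0(t)=\omega\sinh t$ for $t\ge r/2$. At $r/2$ the left and right derivatives are
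\[
\big(1+\omega^2\sinh^2(r/2)\big)^{1/2}<\big(\omega^2+\omega^2\sinh^2(r/2)\big)^{1/2}.
\]
Hence $\tau_0''-\tau_0$ is a positive point mass.

Put $\tau=\tau_0*\chi$, where $\chi\ge0$ is smooth, even, supported in $(-r/4,r/4)$, and satisfies $\int\chi(u)\cosh u\,du=1$. Convolution by $\chi$ fixes the solutions of $f''=f$. Thus $\tau$ is smooth, $\tau''\ge\tau$, and $\tau=\tau_0$ outside $(r/4,3r/4)$. On $[t_0,r]$ this profile defines a smooth disc, hyperbolic near its centre. Its area is $O(r^2)$, since $t_0=O(r)$.
\end{proof}

For $0<\lambda\le1$, give the cylinder $(\R/\lambda\Z)\times\R$ the profile $\cosh t$. The \emph{neck} $F_\lambda$ is the annulus between the closed geodesic $t=0$, its \emph{inner boundary}, and the simple geodesic loop around the cylinder based at a point of height $2$, its \emph{outer boundary}. It is a piece. The least height $t_1$ of the loop satisfies $\tanh t_1=\tanh2/\cosh(\lambda/2)$, so $t_1>1$. Therefore
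\begin{equation}\label{neck}
\{0\le t\le1\}\subset F_\lambda\subset\{0\le t\le2\},\qquad \area(F_\lambda)\le\lambda\sinh2 .
\end{equation}
A geodesic which enters by an inner port $(x,\theta)$ has, at time $u$, the height $t$ given by $\sinh t=\cos\theta\,\sinh u$. If $|\theta|\le\pi/6$, it therefore leaves through the outer boundary before time $3$. We call these inner ports \emph{fast}. They carry half of the measure of the inner ports.

\subsection{Gluing along the boundary}

A \emph{gluing} of $B$ is a subdivision of $B$ into finitely many geodesic arcs, paired by isometries which reverse the boundary orientation. It is a length-preserving involution $\varpi$ of $B$, defined away from the vertices. The quotient $P/\varpi$ is an oriented surface, smooth and hyperbolic along the open arcs. The outward normal at $x$ becomes the inward normal at $\varpi x$, and oriented angles are preserved. Consequently
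\begin{equation}\label{rule}
\text{a geodesic which leaves by $(x,\theta)$ enters at once by $(\varpi x,\theta)$.}
\end{equation}

\begin{lem}\label{glue}
Suppose that $B$ meets every component of $P$, and let $\varpi$ be any measure-preserving involution of $B$. There are gluings $\varpi_k$, converging to $\varpi$ in measure, such that each $P/\varpi_k$ is a connected cone surface.
\end{lem}

\begin{proof}
Cut $B$ into geodesic arcs $I_i$ of length at most $1/k$, and put
\[
m_{ij}=\Big(1-\frac1k\Big)|I_i\cap\varpi I_j|+\frac{|I_i|\,|I_j|}{k|B|}.
\]
These numbers are positive and symmetric, and $\sum_jm_{ij}=|I_i|$. Cut $I_i$ into arcs $I_{ij}$ of length $m_{ij}$. Pair $I_{ij}$ with $I_{ji}$ when $i\neq j$, and pair the two halves of $I_{ii}$.

Cut the two arcs of each pair into three equal parts, with vertices $p_0,\dots,p_3$ and $q_0,\dots,q_3$ listed in the boundary orientation. For $l=1,2,3$, glue $[p_{l-1},p_l]$ to $[q_{l-1},q_l]$, reversing the orientation. This defines $\varpi_k$, and $\varpi_k\to\varpi$ by (F2). The quotient is connected because all the $m_{ij}$ are positive. The vertices are identified as follows:
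\[
p_0\sim q_1\sim p_2\sim q_3,\qquad q_0\sim p_1\sim q_2\sim p_3 .
\]
So each vertex of the quotient receives two angles equal to $\pi$, and at least one more positive angle. Its total angle exceeds $2\pi$.
\end{proof}

The involution $\varpi$ may have fixed points. When $\varpi$ is the identity, \eqref{rule} says that most geodesics which reach $B$ are sent back along nearly the same path. This effect will take the place of focusing.

\begin{lem}\label{trapped}
In a piece $P$, almost every geodesic reaches $\partial P$ in both directions.
\end{lem}

\begin{proof}
We may assume that $P$ is connected. Push its boundary slightly outwards and approximate it by broken geodesics. This gives a piece $P^+$ containing $P$ in its interior. Apply Lemma \ref{glue} to all of $\partial P^+$, and then Lemma \ref{smooth} with small discs. We obtain a closed, connected, negatively curved surface in which $P$ is a proper closed subset. By Theorem \ref{hopf}, almost every geodesic of this surface meets the complement of $P$ in both directions.
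\end{proof}

For almost every $w\in\Sigma(\partial P)$, the geodesic which enters by $w$ first leaves after a time $\ell(w)$, by a port $\alpha(w)$. The \emph{scattering map} $\alpha$ is a measure-preserving involution without fixed points, and $\ell\circ\alpha=\ell$. By Lemma \ref{trapped} and Santal\'o's formula,
\begin{equation}\label{santalo}
(w,t)\longmapsto\phi_tw,\qquad w\in\Sigma(\partial P),\quad 0<t<\ell(w),
\end{equation}
is an isomorphism of measure spaces onto $UP$, where the Liouville measure has total mass $2\pi\area(P)$. We use the same notation $\Sigma,\alpha,\ell$ for triangles of any constant curvature $K\le0$.

\section{Construction of surfaces with prescribed excursions}

This section is devoted to the following approximation result.

\begin{theo}\label{router}
Let $P$ be a piece, let $B$ be a union of boundary components which meets every component of $P$, and let $\beta$ be a measure-preserving involution of $\Sigma(B)$. There are finite disjoint unions $Q_k$ of hyperbolic triangles, and connected cone surfaces $P_k$ obtained from $P\sqcup Q_k$ by a gluing of $B\sqcup\partial Q_k$, with the following properties.
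\begin{itemize}
\item[\bf (i)] $\area(Q_k)\to0$.
\item[\bf (ii)] For almost every $w\in\Sigma(B)$, the geodesic of $P_k$ which leaves $P$ by $w$ next enters $P$ by a port $\beta_k(w)\in\Sigma(B)$, after a time $d_k(w)$ and without meeting a cone point. The map $\beta_k$ is a measure-preserving involution.
\item[\bf (iii)] $\beta_k\to\beta$ and $d_k\to0$ in measure.
\end{itemize}
\end{theo}

We first solve the problem with flat triangles of any size and with measurable identifications.

\subsection{Networks}

A \emph{network over $B$} is a finite disjoint union $Q$ of triangles, together with a measure-preserving involution $\gamma$ of $\Sigma(B\sqcup\partial Q)$, called the \emph{wiring}. The triangles are Euclidean unless stated otherwise. The network is \emph{plain} if $\gamma(x,\theta)=(\varpi x,\theta)$ for a measure-preserving involution $\varpi$ of $B\sqcup\partial Q$.

Let $\alpha$ and $\ell$ be the scattering map and the crossing time of $Q$, extended by $\alpha=\mathrm{id}$ and $\ell=0$ on $\Sigma(B)$. The \emph{response} of the network is the first return map of $\alpha\circ\gamma$ to $\Sigma(B)$. The \emph{delay} is the sum of $\ell$ along the orbit up to that return. In words, we follow a wire, cross a triangle, follow a wire, and so on until we are back at $B$. By Poincar\'e recurrence, the response is defined almost everywhere and preserves the measure. It is an involution, as one sees by reading an itinerary backwards.

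Two properties will be used.

\medskip
\noindent{\bf Continuity.} If $(\gamma_k,\alpha_k,\ell_k)\to(\gamma,\alpha,\ell)$ in measure on a fixed space of ports, then the responses and the delays converge in measure. Indeed, outside a set of small measure, the limiting itinerary has a bounded number of steps. By (F1), each of these steps converges in measure, and so does the indicator of its lying in $\Sigma(B)$.

\medskip
\noindent{\bf Substitution.} Suppose that the wiring of $(Q,\gamma)$ is the response of a plain network $(Q',\gamma')$ over $B\sqcup\partial Q$. Then $(Q\sqcup Q',\gamma')$ is a plain network over $B$ with the same response as $(Q,\gamma)$, because a first return map can be computed in stages.

\medskip
Call an involution of $\Sigma(B)$ \emph{attainable} if it is a limit in measure of responses of plain networks. Limits of attainable involutions are attainable. By the two properties above,
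\begin{equation}\label{subst}
\text{a network with attainable wiring has attainable response.}
\end{equation}
These notions depend only on the measure space $B$. In the next two lemmas we identify it with an interval $[0,b]$, where $b>0$ is arbitrary.

\subsection{Sorting geodesics by direction}

\begin{lem}\label{sort}
Every measure-preserving involution of $\Sigma(B)$ which preserves the coordinate $\theta$ is attainable.
\end{lem}

\begin{proof}
Cut $B$ into $n$ equal intervals and write its points as $(i,x)$, with $1\le i\le n$ and $0\le x<b/n$. An involution $\sigma$ of $\{1,\dots,n\}$ acts on $B$ by $(i,x)\mapsto(\sigma i,x)$.

Any measure-preserving involution $\varpi$ of $B$ is a limit of such maps as $n\to\infty$. To see this, fix a fine partition of $B$ into intervals $I_p$ and a small $\delta>0$. For large $n$ and each $p<q$, we can exchange $\lfloor(1-\delta)n|I_p\cap\varpi I_q|/b\rfloor$ of the small intervals contained in $I_p$ with as many contained in $I_q$, using no small interval twice. Fix all the others, and apply (F2).

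The given involution has the form $(z,\theta)\mapsto(\varpi_\theta z,\theta)$, where $\varpi_\theta$ is a measure-preserving involution of $B$ for almost every $\theta$. For each $n$ and $\theta$, let $\sigma(\theta)$ be the first involution, in a fixed list, which best approximates $\varpi_\theta$ in $L^1$. By dominated convergence, it is enough to treat the maps
\begin{equation}\label{labels}
(i,x,\theta)\longmapsto(\sigma(\theta)i,x,\theta),
\end{equation}
with $n$ fixed and $\sigma(\cdot)$ measurable.

Take $n$ copies of the rectangle $[-h^2,h^2]\times[0,h]$, with $h$ large. Regard each copy as two triangles wired along their common diagonal. Wire the point $(i,x)$ of $B$ to the point $(x,0)$ of the $i$-th copy. Wire the point $(X,h)$ of the $i$-th copy to the point $(X,h)$ of the copy with index $\sigma(\arctan(-X/h))\,i$. Let the wiring fix all other boundary points. This is a plain network.

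Outside a set of ports whose measure tends to $0$ as $h\to\infty$, the itinerary of $(i,x,\theta)$ crosses the $i$-th rectangle and leaves its top side by the port $(X,\theta)$, where $X=x-h\tan\theta$. It then enters a rectangle by the port with the same coordinates. So it runs along the same chord in the opposite direction, and leaves by the bottom port $(x,\theta)$. The response is
\[
(i,x,\theta)\longmapsto\big(\sigma(\arctan(\tan\theta-x/h))\,i,\ x,\ \theta\big).
\]
Translations of the variable $\tan\theta$ are continuous in measure. Hence this map tends to \eqref{labels} as $h\to\infty$.
\end{proof}

\subsection{Changing the direction}

\begin{lem}\label{turn}
Every measure-preserving involution $\beta$ of $\Sigma(B)$ is attainable.
\end{lem}

\begin{proof}
We first claim that two subsets $V,W$ of $\Sigma(B)$ of equal positive measure are related by a measure-preserving bijection which changes $\theta$ only by rational numbers. Let $V_\theta\subset B$ be the slice of $V$ at $\theta$. The map
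\[
(x,\theta)\longmapsto\big(\cos\theta\,|V_\theta\cap[0,x]|,\ \theta\big)
\]
identifies $V$ with the plane region $\{(u,\theta):0<u<\cos\theta\,|V_\theta|\}$, carrying Lebesgue measure. Do the same for $W$. Translate the first region by $c$ in the variable $\theta$. The measure of its intersection with the second region is a continuous function of $c$ with positive integral, so it is positive for some rational $c$. This matches subsets of $V$ and $W$ of positive measure, and the claim follows by exhaustion.

Cut $\Sigma(B)$ into finitely many sets $C_i$ of small diameter. For $i<j$, use the claim to exchange the sets $C_i\cap\beta C_j$ and $C_j\cap\beta C_i$, which have equal measure. Take the identity on each $C_i\cap\beta C_i$. We obtain an involution $\beta'$ such that $\beta'w$ and $\beta w$ always lie in the same $C_j$. Next, replace $\beta'$ by the identity on a suitable invariant set of small measure. This shows that it is enough to treat involutions $\beta$ with the following two properties:
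\begin{itemize}
\item $\beta$ changes $\theta$ by finitely many amounts $0,\pm c_1,\dots,\pm c_r$, with $0<c_j<\pi$;
\item for some $\theta_0<\pi/2$, it fixes every port with $|\theta|>\theta_0$.
\end{itemize}

Let $E_j$ be the set on which $\beta$ lowers $\theta$ by $c_j$. Let $Q_j$ be the triangle with apex $0\in\mathbb C$ and with two sides of length $b/\cos\theta_0$ on the rays of arguments $0$ and $c_j$. For $w=(x,\theta)\in E_j$, let $e_j(w)$ be the port of the first side at distance $x$ from the apex, with angle $\theta$. The line entering by $e_j(w)$ has direction $\theta+\pi/2$. It meets the second ray at distance
\[
\frac{x\cos\theta}{\cos(\theta-c_j)}\le\frac b{\cos\theta_0}
\]
from the apex. There the inward normal has direction $c_j-\pi/2$, so the port $\alpha(e_j(w))$ has angle $\theta-c_j$.

For $w\in E_j$, wire $w$ to $e_j(w)$, and wire $\beta w$ to $\alpha(e_j(w))$. On the rest of $\Sigma(B)$, use $\beta$ as the wiring. Fix all unused ports of the triangles. This wiring is a measure-preserving involution which preserves $\theta$, and its response is $\beta$. Lemma \ref{sort} and \eqref{subst} conclude the proof.
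\end{proof}

\subsection{From networks to surfaces: proof of Theorem \ref{router}}

By Lemma \ref{turn} and a diagonal argument, we may assume that $\beta$ is the response of a plain network $(Q,\varpi)$. Let $d$ be its delay.

Replace each triangle of $Q$ by the triangle of curvature $-1/k^2$ with the same side lengths, and keep the wiring. Call the result $Q^{(k)}$. Its area is bounded, and its scattering map and crossing time converge almost everywhere to those of $Q$. By continuity, its response $\rho_k$ tends to $\beta$, and its delay $d^{(k)}$ tends to $d$, in measure.

Let $Q_k$ consist of $k$ copies of $Q^{(k)}$, each with its lengths divided by $k$. These triangles have curvature $-1$, and $\area(Q_k)=\area(Q^{(k)})/k\to0$. Cut $B$ into arcs of length at most $1/k$, and cut each arc into $k$ equal parts. Let $f_i\colon B\to B$ map each arc affinely onto its $i$-th part, and let it act on ports without changing $\theta$. The sets $f_i(B)$ partition $B$. Each $f_i$ divides lengths by $k$ and moves points by at most $1/k$.

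Wire $f_i(B)$ and the $i$-th copy together by the rescaled involution $\varpi$. This gives a plain network of hyperbolic triangles. At the port $f_i(w)$, its response is $f_i(\rho_kw)$ and its delay is $d^{(k)}(w)/k$. Choose $w$ according to the measure of $\Sigma(B)$, and $i$ uniformly. Then $f_i(w)$ has the same distribution as $w$, and lies within $1/k$ of it. By Lusin's theorem, the distance between $\beta(f_iw)$ and $\beta(w)$ tends to $0$ in measure. So does the distance between $f_i(\rho_kw)$ and $\beta(w)$. The new responses therefore tend to $\beta$, and the new delays tend to $0$, in measure.

Finally, for each fixed $k$, apply Lemma \ref{glue} to the piece $P\sqcup Q_k$. It approximates the wiring by a gluing of $B\sqcup\partial Q_k$ whose quotient $P_k$ is a connected cone surface. By continuity, the response and the delay change as little as we wish. Almost every itinerary avoids the vertices. By \eqref{rule}, the response and the delay of this gluing are the maps $\beta_k$ and $d_k$ of the statement. \qed

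\section{Towers versus geodesic segments}\label{sectowers}

Let $A$ be a non-atomic measure space and let $\ell\colon A\to(0,\infty)$ be integrable. The \emph{tower} with base $A$ and heights $\ell$ is
\[
\cT=\{(a,t,\pm):a\in A,\ 0<t<\ell(a)\}.
\]
It carries the product measure, of \emph{mass} $|\cT|=2\int_A\ell$. It also carries the flip $(a,t,\pm)\mapsto(a,t,\mp)$ and the partially defined flow $\phi_u(a,t,\pm)=(a,t\pm u,\pm)$. Its \emph{width} is $|A|$. The fibre over $a$ is a \emph{segment}, of length $\ell(a)$, taken with both orientations. A \emph{subtower} is a measurable union of segments.

An \emph{embedding} of $\cT$, into a tower or into a reversible flow, is a measure-preserving injection which commutes with the flip and with the flow.

By \eqref{santalo}, the unit tangent bundle of a piece $P$ is a tower. Its base is any fundamental domain for $\alpha$ in $\Sigma(\partial P)$, and the two \emph{ends} of a segment are ports $w$ and $\alpha(w)$. Free reversible flows are towers too, by the following form of Rokhlin's lemma.

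\begin{lem}\label{rokhlin}
Let $Y$ be a free reversible flow. For every $L>0$ and $\zeta>0$, some tower of constant height $L$ and mass at least $1-\zeta$ embeds in $Y$.
\end{lem}

\begin{proof}
By the theorem of Ambrose and Kakutani \cite{AmK}, there is a Borel set $D$ which almost every orbit visits at a locally finite set of times, unbounded in both directions. Replacing $D$ by $D\cup\iota D$, we may assume that it is invariant under $\iota$.

Put $L'=L/\zeta$. Join two distinct points of $D/\iota$ when they have representatives on one orbit, at a time distance at most $L'$. This Borel graph is locally finite, so it has a maximal independent set which is Borel \cite[Section 4]{KST}. Let $D'\subset D$ be the preimage of this set. By maximality, almost every orbit visits $D'$ at times unbounded in both directions. By independence and freeness, successive visits are more than $L'$ apart.

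So $Y$ is a flow built under a function over $D'$, with roof greater than $L'$. The base measure is finite. It has no atoms, because an atom would give infinite mass to its non-periodic orbit. The involution $\iota$ permutes the orbit intervals between successive visits, and by freeness it fixes none of them. Choosing measurably one interval in each pair identifies $Y$ with a tower of heights greater than $L'$. Cut each segment into intervals of length $L$ and discard the remainder. The mass lost is at most $L/L'=\zeta$.
\end{proof}

\begin{lem}\label{pack}
Let $\cT$ have heights at most $H$, and let $\cU$ have heights at least $H'$. If $|\cT|<(1-2H/H')\,|\cU|$, then $\cT$ embeds in $\cU$.
\end{lem}

\begin{proof}
Round the heights of $\cT$ up to multiples of a small number. Since the width is finite, the inequality still holds. There are now finitely many heights $h_j\le2H$, with corresponding subtowers $\cT_j$. Split $\cU$ into subtowers $\cU_j$ with masses proportional to the $|\cT_j|$. Cut each segment of $\cU_j$ into intervals of length $h_j$; this loses a fraction at most $2H/H'$ of the mass. We obtain a tower of constant height $h_j$ which is wider than $\cT_j$. Both bases are standard and non-atomic, so the base of $\cT_j$ embeds in the other one.
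\end{proof}

Suppose that $\cT$ is embedded in a tower $\cU$ with base $A$. Let $E$ be a subset of the base of $\cT$, and let $E_a$ be the set of segments of $E$ which lie in the segment $a$ of $\cU$. Comparing masses gives $\int_E\ell=\int_A\sum_{e\in E_a}\ell(e)\,da$. This holds for every $E$, and $\ell>0$. Hence
\begin{equation}\label{count}
|E|=\int_A\#E_a\,da .
\end{equation}
In particular, almost every segment of $\cU$ contains only finitely many segments of $\cT$. The gaps which they leave form a tower of finite width. When $\cT$ is a subtower of $UP$, formula \eqref{count} also holds for sets of ends, because $\alpha$ preserves the measure.

\section{Existence of exotic geodesic flows}\label{secexist}

Fix a free reversible flow $Y$, and fix $S$ and $C$ as in Theorem \ref{main}. From now on, all Liouville measures and all measures on ports are divided by $2\pi\area(S)$. Thus $|UP|=\area(P)/\area(S)$.

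A \emph{model} is a pair $(M,\psi)$ such that:
\begin{itemize}
\item $M$ is a connected piece whose \emph{deficit} $s=1-|UM|$ is positive;
\item $\psi$ is an embedding in $Y$ of a subtower $\cT\subset UM$ with $|UM\setminus\cT|\le s^2/4$.
\end{itemize}
Distances between unit vectors are taken in the Sasaki metric.

\subsection{Improving a model}

\begin{prop}\label{step}
Let $(M,\psi)$ be a model with deficit $s$. Let $\eps\in(0,1/4)$ be so small that the $3\eps$-neighbourhood of $\partial M$ in $M$ is hyperbolic and carries Liouville measure at most $s$. Let $M^\circ$ be the set of points of $M$ at distance at least $\eps$ from $\partial M$. There is a model $(M',\psi')$, with deficit at most $s/2$, which has the following properties.
\begin{itemize}
\item[\bf (i)] $M'$ contains an isometric copy of $M^\circ$, at distance at least $1/2$ from $\partial M'$. On $M'\setminus M^\circ$, the curvature is $-1$ outside a set of area at most $\eps$.
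\item[\bf (ii)] There is a set $G\subset UM^\circ$, with $|G|\ge1-5s$, on which $\psi'^{-1}\circ\psi$ is defined. For $v\in G$, the vector $\psi'^{-1}\psi(v)$ is joined to $v$ by a path of length less than $\eps$ in $UM^\circ$.
\end{itemize}
\end{prop}

\begin{proof}
Put $\eta=s^2/4$. Let $\zeta>0$ be small in terms of $s$ and $\area(S)$. The constants in $O(\zeta)$ are absolute.

\medskip
\noindent\emph{Step 1: making room for the segments which are not embedded.}
Choose $H\ge1$ such that the segments of $UM$ longer than $H$ have mass at most $\zeta$, hence also width at most $\zeta$. Let $\cT_0$ be the subtower of all the other segments. Put $L=(2H+8)/\zeta$. By Lemma \ref{rokhlin}, there is a tower $\cR\subset Y$ of constant height $L$ with $|\cR|\ge1-\zeta$. We call its segments \emph{columns}. The \emph{core} of a column is its part between the heights $4$ and $L-4$. The cores have total mass at least $1-2\zeta$.

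Say that a segment of $\cT_0$ is \emph{placed} if $\psi$ is defined on it and maps it into a core. An embedded segment of $\cT_0$ is placed as soon as its image meets a column between the heights $H+4$ and $L-H-4$. So the segments of $\cT_0$ which are not placed have mass at most $\eta+2\zeta$. The placed mass lies between $1-s-\eta-3\zeta$ and $1-s$.

The mass of the columns and the placed mass which they contain define two non-atomic measures on the base of $\cR$. By Lyapunov's convexity theorem, we can split $\cR$ into subtowers $\cR_1,\cR_2,\cR_3$ which carry the respective fractions
\[
1-s,\qquad s-\eta,\qquad\eta
\]
of both measures. Keep the segments placed in $\cR_1$ where they are. The other segments of $\cT_0$ have mass at most
\[
s(1-s)+\eta+2\zeta=s-3\eta+2\zeta .
\]
The cores of $\cR_2$ have mass at least $s-\eta-2\zeta$, and $2H/(L-8)\le\zeta$. For small $\zeta$, Lemma \ref{pack} therefore embeds all these other segments in the cores of $\cR_2$. We leave $\cR_3$ empty.

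Let $\cC$ be the tower of the cores of $\cR_1\cup\cR_2$. We have $|\cC|=1-\eta+O(\zeta)$. We have constructed an embedding $\psi_1\colon\cT_0\to\cC$ which agrees with $\psi$ on a subtower of mass at least
\begin{equation}\label{agree}
(1-s)(1-s-\eta-3\zeta)\ge1-3s .
\end{equation}

\medskip
\noindent\emph{Step 2: filling the gaps.}
Put $\kappa=\zeta\eps/(2L)$. The gaps of $\psi_1(\cT_0)$ in $\cC$ form a tower. Outside a subtower of mass at most $\kappa/2$, its heights are bounded below by a positive number. A finite disjoint union $\Delta$ of hyperbolic triangles can have any prescribed area while all its triangles are arbitrarily small. By Lemma \ref{pack}, we can therefore choose $\Delta$, possibly empty, and extend $\psi_1$ to an embedding
\[
\psi_1\colon\cT_1=\cT_0\sqcup U\Delta\longrightarrow\cC,\qquad |\cC\setminus\psi_1(\cT_1)|\le\kappa .
\]
Call a column of $\cR_1\cup\cR_2$ \emph{good} if the uncovered part of its core has length at most $\eps/2$. The other columns of $\cR_1\cup\cR_2$ have width at most $\kappa/\eps$, hence mass at most $\zeta$. Each good column contains at least one segment of $\cT_1$.

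\medskip
\noindent\emph{Step 3: reading the wiring in $Y$.}
Almost every core contains finitely many segments of $\cT_1$. Whenever two of them are consecutive, let $\beta$ exchange their two facing ends. By \eqref{count}, this partial involution of $\Sigma(\partial M\sqcup\partial\Delta)$ preserves the measure.

Let $E$ be the set of ports on which it is not yet defined. It consists of the two extreme ends in each occupied core, and of the ends of the segments longer than $H$. Since $\cR$ has width at most $1/(2L)$, we have $0<|E|\le1/L+2\zeta\le3\zeta$. For small $\zeta$, there is a neck $F=F_\lambda$ whose fast ports have measure $|E|$. By \eqref{neck}, $|UF|=O(\zeta)$. Let $\beta$ exchange $E$ with the set of fast ports by any measure-preserving bijection, and let it fix the other inner ports.

Put $P=M\sqcup\Delta\sqcup F$, and let $B$ be all of $\partial P$ except the outer boundary of $F$. Then $\beta$ is a measure-preserving involution of $\Sigma(B)$, and
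\begin{equation}\label{masses}
|UP|=|\cT_1|+O(\zeta),\qquad |\cT_1|=1-\eta+O(\zeta).
\end{equation}

An \emph{ideal trajectory} follows geodesics in $P$, and enters at once by $\beta w$ whenever it leaves by a port $w\in\Sigma(B)$. Each good column $a$ determines such a trajectory. It enters $F$ by an outer port $w_-(a)$ and crosses $F$ in a time $u(a)<3$. It then runs through the segments of the core of $a$, from the lowest to the highest. Finally it crosses $F$ again, in a time less than $3$, and leaves by an outer port $w_+(a)$. By \eqref{count}, the maps $w_-$ and $w_+$ are measure-preserving injections. Their images $W_-$ and $W_+$ are disjoint.

Start this trajectory at time $4-u(a)$. It then lives within the time interval $[1,L-1]$. If $\psi_1(v)=(a,t,+)$, the trajectory passes through $v$ at a time in $[t-\eps/2,\,t]$, since it skips only the gaps.

\medskip
\noindent\emph{Step 4: the new surface.}
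Apply Theorem \ref{router} to $(P,B,\beta)$. Let $c_{k,a}$ be the geodesic of $P_k$ which enters by $w_-(a)$ at time $4-u(a)$, followed until it leaves $P_k$. Its successive ports are obtained by applying $\alpha$ and $\beta_k$ in turn, where $\alpha$ is the scattering map of $P$. For the ideal trajectory one applies $\alpha$ and $\beta$, a finite number of times.

By (F1), after passing to a subsequence, the following holds for almost every good $a$. For large $k$, the geodesic $c_{k,a}$ avoids the cone points and crosses $P$ as many times as the ideal trajectory does. Its ports and its crossing times converge to the ideal ones, and the time spent outside $P$ tends to $0$. For large $k$, its last port lies in $W_+$.

We can therefore fix $k$, with $|UQ_k|\le\zeta$, and discard good columns of total mass at most $\zeta$, so that the remaining columns $a$ satisfy:
\begin{itemize}
\item[(a)] $c_{k,a}$ avoids the cone points, lives within the time interval $(0,L)$, and leaves by a port of $W_+$;
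\item[(b)] if $v\in\cT_0$ is based at distance more than $3\eps$ from $\partial M$ and $\psi_1(v)=(a,t,+)$, then $\dot c_{k,a}(t)$ lies in $UM$, at distance less than $\eps$ from $v$.
\end{itemize}
For (b), we use the time error of at most $\eps/2$ from Step 3, and the continuous dependence of each of the finitely many crossings on its entry port.

Now smooth the cone points by Lemma \ref{smooth}, and call the resulting piece $M'$. Take the discs of radius less than $\eps$, and so small that:
\begin{itemize}
\item the new discs have total area at most $\eps$;
\item the Liouville mass changes by at most $\zeta$;
\item the remaining columns $a$ for which $c_{k,a}$ meets a disc have mass at most $\zeta$.
\end{itemize}
The last condition can be met because each $c_{k,a}$ is compact and avoids the cone points. Discard these columns too. The boundary of $M'$ is the outer boundary of $F$. A path from $M^\circ$ to this boundary must cross the part of $F$ between the heights $\eps$ and $1$. This proves (i).

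For the columns which remain, define
\[
\psi'\big(\pm\dot c_{k,a}(t)\big)=(a,t,\pm)\in\cR\subset Y .
\]
By (a), each $c_{k,a}$ is a whole segment of $UM'$ with exactly one end in $W_-$. Different columns thus give different segments. As $w_-$ preserves the measure, \eqref{santalo} shows that $\psi'$ is an embedding of a subtower $\cT'\subset UM'$.

Increasing $k$ at the moment of its choice if necessary, we may assume that the length of each remaining $c_{k,a}$ is at least $1-\zeta$ times the length of its ideal trajectory. Only columns of mass $O(\zeta)$ have been discarded, so $|\cT'|\ge|\cT_1|-O(\zeta)$. By \eqref{masses},
\[
s':=1-|UM'|=\eta+O(\zeta),\qquad |UM'\setminus\cT'|=O(\zeta).
\]
If $\zeta$ is small compared with $\eta^2$, then $0<s'\le s/2$ and $|UM'\setminus\cT'|\le s'^2/4$. So $(M',\psi')$ is a model.

Let $G$ be the set of vectors $v$, based at distance more than $3\eps$ from $\partial M$, such that $\psi(v)=\psi_1(v)$ lies in a remaining column. By \eqref{agree}, $|G|\ge1-4s-O(\zeta)\ge1-5s$. Property (b) gives (ii), since the flip is an isometry.
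\end{proof}

\subsection{From models to a complete surface: proof of Theorem \ref{main}}

Cut off each cusp of $S$ along a geodesic loop placed high in the cusp. This leaves a connected piece $M_0$ which contains $C$ in its interior, with deficit $s_0\in(0,1)$. Remove from $UM_0$ a subtower of mass at most $s_0^2/4$, so that the remaining heights are bounded. By Lemmas \ref{rokhlin} and \ref{pack}, what remains embeds in $Y$. We obtain a model $(M_0,\psi_0)$.

Identify $Y$ with $[0,1]$ as a measure space. Suppose that $(M_n,\psi_n)$ is constructed, with deficit $s_n$. By Lusin's theorem, $\psi_n$ is defined and continuous on a compact set $Z_n\subset UM_n$ with $|UM_n\setminus Z_n|\le2s_n$. Choose $\eps_n\le2^{-n-1}\min(\eps,1)$ small enough for Proposition \ref{step}, and such that points of $Z_n$ at distance less than $\eps_n$ have images at distance at most $2^{-n}$. The proposition gives a model $(M_{n+1},\psi_{n+1})$, a compact set $M_n^\circ$ and a set $G_n$. We have $s_n\le2^{-n}$.

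\medskip
\noindent\emph{The surface.}
By Proposition \ref{step}(i), $M_n^\circ$ lies in the interior of $M_{n+1}^\circ$, at distance at least $1/4$ from its complement. So $\bar X=\bigcup_nM_n^\circ$ is a smooth oriented surface without boundary, with $K\le-1$. Every path of finite length stays in one of the compact sets $M_n^\circ$, hence $\bar X$ is complete. The interior of $M_n$ is connected. Taking $\eps_n$ small enough at each stage, we may thus assume that $M_{n-1}^\circ$ lies in one component of $M_n^\circ$, so that $\bar X$ is connected. For small $\eps_0$, it contains a neighbourhood of $C$.

Since $1-2s_n\le|UM_n^\circ|\le1$, we have $|U\bar X|=1$, that is, $\area(\bar X)=\area(S)$. The curvature is $-1$ outside a set of area at most $\sum_n\eps_n\le\eps$.

\medskip
\noindent\emph{The isomorphism.}
Restrict $\psi_n$ to $UM_n^\circ\subset U\bar X$. It is a measure-preserving injection, whose domain and image have measure at least $1-3s_n$. Let $J_n=\psi_{n+1}^{-1}\circ\psi_n$ on $G_n$. This measure-preserving injection moves points by less than $\eps_n$. So $\psi_n^{-1}$ and $\psi_{n+1}^{-1}$ are within $2^{-n}$ of each other on $\psi_n(G_n)$, a set of measure at least $1-5s_n$.

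In the other direction, let $v\in G_n$ be such that $v$ and $v'=J_nv$ both lie in $Z_n$. Then
\[
|\psi_{n+1}(v')-\psi_n(v')|=|\psi_n(v)-\psi_n(v')|\le2^{-n}.
\]
These vectors $v'$ form a set of measure at least $1-9s_n$.

By the Borel--Cantelli lemma and completeness, $\psi_n$ converges almost everywhere to a map $\Psi\colon U\bar X\to Y$, and $\psi_n^{-1}$ converges almost everywhere to a map $\Psi'\colon Y\to U\bar X$. By (F1), both maps preserve the measure, and they are inverse to each other.

Fix $t\in\R$. For almost every $v$ and all large $n$, the vector $v$ lies in the domain of $\psi_n$, and its orbit between the times $0$ and $t$ stays over $M_n^\circ$. Then
\[
\psi_n(\phi_tv)=\phi_t\psi_n(v),\qquad \psi_n(-v)=\iota\psi_n(v).
\]
By (F1), these identities pass to the limit in measure. Hence $\Psi$ is an isomorphism of reversible flows. \qed

\subsection{Proof of Theorem \ref{nonergodic} and Corollary \ref{list}}

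The geodesic flow of a flat torus is a free reversible flow, because only countably many directions are periodic. It has zero entropy, and the direction is an invariant function with non-atomic distribution. Theorem \ref{main} therefore gives Theorem \ref{nonergodic}.

For Corollary \ref{list}(i), take $Y=\R^2/\Z^2$, $\phi_ty=y+t\xi$ and $\iota y=-y$, with $\xi=(\sqrt2,\sqrt3)$. This reversible flow is free, since $2y$ lies on the orbit of $0$ only for a null set of $y$. Its time-one map is ergodic. Let $\Psi\colon U\bar X\to Y$ be the isomorphism, and let $Z$ be a compact set of measure greater than $1/2$ on which $\Psi$ is continuous. On a set of full measure, $\Psi$ is injective, $\Psi(\phi_nv)=\Psi(v)+n\xi$ for all integers $n$, and the sequence $(\phi_nv)_{n\ge0}$ visits $Z$ with frequency $|Z|$.

Let $v,v'$ belong to this set and to the same stable horocycle. They visit $Z$ simultaneously at arbitrarily large integer times, and the distance between $\phi_nv$ and $\phi_nv'$ tends to $0$. The distance between their images under $\Psi$ does not depend on $n$. By uniform continuity on $Z$ it is zero, so $v=v'$.

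For (ii), take the geodesic flow of a closed hyperbolic surface, which is Bernoulli of entropy $1$ by \cite{OW}, and multiply time by a constant.

For the remaining cases, let $(f_t)$ be an aperiodic probability-preserving flow on a space $\Omega$. The flow $(f_t,f_{-t})$ on $\Omega\times\Omega$, with the involution exchanging the coordinates, is free because orbits are null sets. It is weakly mixing, mixing, or of zero entropy exactly when $(f_t)$ is. Taking for $(f_t)$ a weakly mixing flow which is not mixing gives (iii). Taking the horocycle flow of a closed hyperbolic surface gives (iv). For (v), let $Y$ consist of two copies of $\Omega$, carrying $(f_t)$ and $(f_{-t})$, and let $\iota$ exchange them. \qed

\end{document}
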